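\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Integrable gravitational fields]{Integrable gravitational fields: Euler's two-center problem and the Kerr metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Euler's two-center problem is both a scattering system and a Liouville integrable system. We determine all gravitational fields of isolated bodies with these two properties, for integrals polynomial in the momenta of arbitrary degree. In Newtonian gravity they are the two-center fields (with real, complex conjugate or merged centers) and one triaxial family. In general relativity we prove that a stationary, axisymmetric, asymptotically flat vacuum metric of non-zero mass with an additional invariant Killing tensor, of any rank, is a Kerr metric. Both results are obtained by following the integrals to infinity in a complex null direction.
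\end{abstract}

\maketitle

\section{Introduction}

Euler integrated the motion of a particle attracted by two fixed centers in the 1760s. Two centuries later the same potential, with the centers at complex conjugate points, became a model for the field of an oblate planet \cite{Vinti, AGD}, and Madden \cite{Madden} found a triaxial relative of it. Euler's problem is also the Newtonian counterpart of the Kerr metric: its separation constant corresponds to Carter's constant \cite{Carter, Will}.

Martynchuk, Dullin, Efstathiou and Waalkens \cite{MDEW} studied the Euler problem as a system with two structures, \textit{scattering} and \textit{Liouville integrability}, and introduced invariants for systems that have both. Every isolated gravitating body gives a scattering system. Which bodies also give an integrable one? For an axisymmetric body this is the problem of the \textit{third integral}. In general relativity it is the question whether any stationary axisymmetric vacuum field of an isolated body, other than Kerr's, has an analogue of Carter's constant; see \cite{Brink}.

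Some restriction on the integrals is necessary, since asymptotic velocities are conserved in any scattering system. Knauf and Taimanov \cite{KT} used them to integrate the $N$-center problem at high energies by smooth functions, although its bound motion is chaotic. We consider the classical class of integrals that are polynomial in the momenta. In relativity these are the Killing tensors.

The earlier results known to us concern either integrals of low degree or particular fields. For axisymmetric Newtonian fields, Will \cite{Will} and Markakis \cite{Markakis} showed that a quadratic integral leads to the two-center field, and Markakis excluded quartic integrals. Vollmer \cite{Vollmer} excluded irreducible Killing tensors of rank three for the static Weyl metrics. Among particular fields, non-integrability is known for the $J_2$ problem \cite{IS} and for a Zipoy--Voorhees metric \cite{KM, MPS}. The recent zero-entropy theorems for analytically integrable flows \cite{CJ, LLZ} give obstructions of a different kind, which require chaos on a compact invariant set.

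In the present paper we answer both questions for all degrees. Theorem~\ref{theorem/newton} states that the fields of Euler and Madden, with their degenerations, are the only integrable Newtonian fields. No symmetry is assumed there. Theorem~\ref{theorem/kerr} states that the Kerr metric is the only integrable stationary axisymmetric vacuum field of non-zero mass. In both theorems the integrals need to exist only far from the body.

As in \cite{MDEW}, we start from the behavior of the integrals at infinity. In a real direction only the total mass survives there. In a complex null direction all multipole moments survive with the same weight, and they form a function of one variable. This function is familiar in relativity \cite{BH, Friedrich}. The limiting dynamics is explicitly solvable, and the first correction to it has a residue that can be computed in closed form. A polynomial integral has to be compatible with this residue, and this leaves room for at most two centers. The use of leading terms of integrals and of complex periods as obstructions goes back to Ziglin \cite{Ziglin}.

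The two theorems are stated in Section~\ref{sec/prelim}. Section~\ref{sec/infinity} describes polynomial integrals at infinity, and Section~\ref{sec/model} treats the limiting system. The Newtonian theorem is proved in Section~\ref{sec/newton} and the relativistic one in Section~\ref{sec/kerr}. A discussion follows in Section~\ref{sec/discussion}. Two computations are placed in the Appendix.

\section{Preliminaries} \label{sec/prelim}

Let $x\in\R^3$ be the position and $p$ the momentum. We write $r=|x|$, $\ell=x\times p$ and $L_z=\ell_3$. The dot product is extended to $\C^3$ bilinearly. We work in a region $r>R$ and increase $R$ whenever convenient. A \textit{polynomial integral} of a Hamiltonian $H$ is a polynomial in $p$, with smooth coefficients in this region, that Poisson commutes with $H$.

\subsection{Newtonian fields}

\begin{definition}
A \textit{gravitational field} is a real harmonic function $V\not\equiv0$ in $r>R$ that tends to zero at infinity. It is \textit{integrable} if $H=\frac12|p|^2+V$ has polynomial integrals $I_1,I_2$ such that $H,I_1,I_2$ commute and are independent on a dense set.
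\end{definition}

Cutting $V$ off in a ball, we can write
\begin{equation} \label{eq/mass}
V(x)=-\int\frac{dm(a)}{|x-a|},
\end{equation}
where $m$ is a smooth, compactly supported density, not necessarily positive. The total mass $M=\int dm$ may vanish. There are three known families of integrable fields.

\begin{itemize}
\item[(E)] \textit{Euler's two-center fields}
$$V=-\frac{\mu_1}{r_1}-\frac{\mu_2}{r_2},\qquad r_i^2=(x-c_i)\cdot(x-c_i),$$
where the pairs $(\mu_1,c_1)$ and $(\mu_2,c_2)$ are both real or are complex conjugate. The Kepler field is included.
\item[(D)] \textit{Merged centers}: $V=-M/r-d\cdot x/r^3$, where $d\in\R^3$.
\item[(M)] \textit{Madden's triaxial fields}
$$V=-\frac{M\sqrt{(\lambda_1+a_1)(\lambda_1+a_2)(\lambda_1+a_3)}}{(\lambda_1-\lambda_2)(\lambda_1-\lambda_3)},$$
where $a_i\in\R$ and $\lambda_1\ge\lambda_2\ge\lambda_3$ are the ellipsoidal coordinates, that is, the roots of $\sum x_i^2/(\lambda+a_i)=1$ with denominators cleared.
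\end{itemize}

\begin{theorem} \label{theorem/newton}
A gravitational field is integrable if and only if, after a Euclidean motion, it belongs to one of the families \textup{(E)}, \textup{(D)} and \textup{(M)}.
\end{theorem}

\subsection{Stationary vacuum fields}

Let $(\rho,\varphi,z)$ be cylindrical coordinates, and put $U=z+i\rho$, $W=z-i\rho$. A stationary axisymmetric vacuum metric in Weyl--Papapetrou form is
\begin{equation} \label{eq/metric}
g=-f(dt-\omega\,d\varphi)^2+f^{-1}\big(e^{2\gamma}(d\rho^2+dz^2)+\rho^2d\varphi^2\big).
\end{equation}
It is described by an Ernst potential $\cE=f+i\chi$, a smooth axisymmetric function in $r>R$; see \cite{Ernst}. The field equations are $f\,\nabla^2\cE=\nabla\cE\cdot\nabla\cE$,
\begin{equation} \label{eq/quadratures}
\gamma_U=\frac{(U-W)\,\cE_U\bar\cE_U}{4f^2},\qquad \omega_U=\frac{(U-W)\,\chi_U}{2f^2},
\end{equation}
and \eqref{eq/quadratures} with $U$ and $W$ interchanged. Here $\bar\cE=f-i\chi$.

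\begin{definition}
The metric \eqref{eq/metric} is \textit{asymptotically flat of mass} $M\in\R$ if $\cE=1-2M/r+O(r^{-2})$, $\nabla\cE=O(r^{-2})$ and $\gamma,\omega\to0$ at infinity. It is \textit{integrable} if in $r>R$ it has a Killing tensor that is invariant under $\partial_t$ and $\partial_\varphi$ and is not a polynomial in the inverse metric, $\partial_t$ and $\partial_\varphi$.
\end{definition}

\begin{theorem} \label{theorem/kerr}
A stationary, axisymmetric, asymptotically flat vacuum metric of mass $M\ne0$ is integrable if and only if near infinity it is a Kerr metric.
\end{theorem}

Here all values of the Kerr parameter are allowed, including zero.

\section{Polynomial integrals at infinity} \label{sec/infinity}

Put $s=1/r$ and $X=x/r^2$. Let $\cA$ be the ring of convergent power series in $s,X_1,X_2,X_3$, regarded as functions near infinity. We consider Hamiltonians
\begin{equation} \label{eq/class}
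H=\tfrac12(1+A_1)|p|^2+A_2+s^3A_3L_z+s^4A_4L_z^2,\qquad A_j\in\cA,
\end{equation}
where $A_1$ and $A_2$ are constant multiples of $s$ up to terms of order at least two. By \eqref{eq/mass}, every gravitational field gives such a Hamiltonian.

The group $SO(3)$ acts on functions of $(x,p)$. We say that a function has \textit{spin at most} $l$ if it lies in a sum of irreducible representations of dimension at most $2l+1$. Spin is subadditive under products and Poisson brackets. The term $H^{[i]}$ of \eqref{eq/class} that is homogeneous of degree $-i$ in $x$ has spin at most $i$, and $H^{[0]}=T=\frac12|p|^2$.

\begin{proposition} \label{prop/infinity}
Let $F$ be a polynomial integral of \eqref{eq/class} of degree at most $m$. Then the coefficients of $F$ belong to $r^{3m}\cA$. Moreover, $F=\sum_{j\ge0}F^{[j]}$, where $F^{[j]}$ is homogeneous of degree $m-j$ in $x$ and has spin at most $m+j$.
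\end{proposition}

\begin{proof}
We compactify at infinity, cf.\ \cite{DMMY}. Use the coordinates $s$, $p_r$ and $(x/r,\ell)\in T^*S^2$. Then $|p|^2=p_r^2+s^2|\ell|^2$, and
$$H=\tfrac12p_r^2+s\,h_1(p_r)+s^2h_2,$$
where $h_1$ and $h_2$ are analytic up to $s=0$. Hence $s^{-2}X_H$ is analytic up to $s=0$, and it is transversal to $s=0$ where $p_r\ne0$. Since $F$ is constant along its trajectories, $F$ extends smoothly to this part of the boundary. Now $F$ is a polynomial in $(p_r,\ell)$, so by interpolation its coefficients are smooth up to $s=0$. Their Taylor series give an asymptotic expansion $F\sim\sum F^{[j]}$ with the stated homogeneity, and
$$\{T,F^{[j]}\}=-\sum_{i=1}^j\{H^{[i]},F^{[j-i]}\}.$$

By induction, the right-hand side has spin at most $m+j$. So the component of $F^{[j]}$ of higher spin commutes with $T$, that is, it is a Euclidean Killing tensor of rank at most $m$. Such tensors are polynomials of degree at most $m$ in $p$ and $\ell$ \cite{Thompson}, and have spin at most $m$. This component therefore vanishes.

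In particular, the boundary value of $F$ is analytic. Since $s^{-2}X_H$ is analytic, so are $F$ and its coefficients at $s=0$. Each coefficient of $F^{[j]}$ is thus of the form $r^{m-j}a_j(x/r)$, where $a_j$ is a polynomial of degree at most $2m+j$ and $|a_j|\le C^{j+1}$ on the unit sphere. Expanding in spherical harmonics, we can choose $a_j$ with coefficients bounded in the same way, for a larger $C$. Finally, $s^{2m+j}a_j(x/r)$ is a homogeneous polynomial in $(s,X)$.
\end{proof}

\section{A solvable limiting system} \label{sec/model}

Let $\K$ be the field of convergent Laurent series in $W^{-1/2}$ at $W=\infty$. Consider complex coordinates $U=\sigma^2$ and $W$, with conjugate momenta $p_U$ and $q$, and let $\cR=\K[\sigma,\sigma^{-1},p_U,q]$. Both of our problems will lead to the Hamiltonian
\begin{equation} \label{eq/model}
H_0=p_Uq+\frac{\Phi(W)}{\sigma},\qquad \Phi=\sum_{l\ge0}\phi_lW^{-l-1/2}\in\K\setminus\{0\}.
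\end{equation}
It is one of the known complex systems with a quadratic integral \cite{Hietarinta}. We assign the \textit{weights} $1,0,-\frac32,\frac12$ to $\sigma,W,p_U,q$. Then $H_0$ is homogeneous of weight $-1$, and the Poisson bracket lowers the weight by $\frac12$.

To $\Phi$ we associate the function
$$\Gamma(\eta)=-\int_{-\infty}^{\infty}\Phi'(\eta+y^2)\,dy .$$
The map $\Phi\mapsto\Gamma$ commutes with translations and sends $(W-o)^{-1/2}$ to $(\eta-o)^{-1}$. Hence it sends $(W-o)^{-j-1/2}$ to a non-zero multiple of $(\eta-o)^{-j-1}$. In particular, if $\Gamma$ is rational, then $\Phi$ is algebraic, and a pole $o$ of $\Gamma$ of order $j+1$ corresponds to a singularity of $\Phi$ of order exactly $j+\frac12$. The \textit{degree} of a rational $\Gamma$ is the number of its poles, counted with multiplicity.

\subsection{Integrals}

On the level $H_0=1$ we use the coordinates $W$, $y=\sigma p_U$ and $q$, and the time $\tau$ given by $dt=\sigma\,d\tau$. Then $\sigma=yq+\Phi$, and the flow is generated by
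\begin{equation} \label{eq/D}
D=y\,\partial_W+\tfrac12\,\partial_y-\Phi'\,\partial_q,\qquad D\sigma=q/2 .
\end{equation}
It is regular at $\sigma=0$ and transversal to the surface $\Sigma=\{\sigma=0,\ q\ne0\}$. On $\Sigma$ we use the coordinates $(W,q)$, so that $y=-\Phi/q$. The functions
$$\eta=W-y^2,\qquad c=q+2\int_0^y\Phi'(\eta+y_1^2)\,dy_1$$
are constant along the flow.

We call an integral $G\in\cR$ of $H_0$ \textit{trivial} if it is constant on the level $H_0=1$. By scaling, a homogeneous trivial integral is a constant multiple of a power of $H_0$.

\begin{lemma} \label{lemma/integrals}
On the level $H_0=1$, a non-zero integral $G\in\cR$ is a polynomial in $y$ and $q$ over $\K$. If $n$ is its degree in $q$, then its leading coefficient is $P(W-y^2)$ for a polynomial $P$. If $n\ge1$, then $\Gamma$ is rational.
\end{lemma}

\begin{proof}
Write $G=A/\sigma^N$, where $A\in\K[y,q]$ and $N\ge0$ is minimal. If $N>0$, then $DG=0$ reads $\sigma DA=NqA/2$. Since $\sigma=yq+\Phi$ is irreducible, it divides $A$, a contradiction. So $G=\sum_{j\le n}g_j(W,y)q^j$, and
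$$Dg_n=0,\qquad Dg_{n-1}=n\Phi'g_n .$$
The first equation gives $g_n=P(W-y^2)$ with $P=g_n(\cdot,0)$. As $g_n$ is a polynomial in $y$, the Taylor series of $P$ terminates. Integrating the second equation along $W=\eta+y^2$, for a large $\eta>0$, we get
$$2nP(\eta)\int_{-Y}^{Y}\Phi'(\eta+y^2)\,dy=g_{n-1}(\eta+Y^2,Y)-g_{n-1}(\eta+Y^2,-Y).$$
The right-hand side is a Laurent series in $1/Y$ whose coefficients are polynomials in $\eta$. Letting $Y\to\infty$, we see that $nP\Gamma$ is a polynomial.
\end{proof}

It follows that $G|_\Sigma$ is a Laurent polynomial in $q$ with leading term $P(W)q^n$.

\subsection{The residue of a perturbation}

For $H_1\in\cR$, let $K$ be the function on $\Sigma$ whose value at a point is the residue there of $H_1\,dt$ along the complex trajectory of $H_0$.

\begin{lemma} \label{lemma/residue}
Let $G,G_1\in\cR$ satisfy $\{G,H_0\}=0$ and $\{G,H_1\}+\{G_1,H_0\}=0$. Then $dG\wedge dK=0$ on $\Sigma$.
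\end{lemma}

\begin{proof}
Let $C$ be a small loop around $\sigma=0$ in a trajectory. The formula $2\pi iK=\oint_CH_1\,dt$ defines a holomorphic integral of $H_0$ near $C$, also on the nearby levels. The flow of $G$ commutes with that of $H_0$, so it carries $C$ to loops in nearby trajectories and preserves $dt$. Hence
$$2\pi i\,\{K,G\}=\oint_C\{H_1,G\}\,dt=\oint_C\{G_1,H_0\}\,dt=\oint_CdG_1=0 .$$
Three commuting functions in two degrees of freedom are dependent, so $dH_0\wedge dG\wedge dK=0$ near $C$. Both $G$ and $K$ are constant along $D$, and the claim follows.
\end{proof}

By \eqref{eq/D}, along a trajectory $dt=(2\sigma/q)\,d\sigma$ and $d/d\sigma=(2/q)D$. For $B\in\K$ the form $B\sigma^{-1}dt$ has no residue. Using $yq=-\Phi$ on $\Sigma$, we find
\begin{equation} \label{eq/residues}
\Res\frac{B\,dt}{\sigma^2}=\frac{2B}{q},\qquad
\Res\frac{B\,dt}{\sigma^3}=\frac{4(B\Phi'-B'\Phi)}{q^3},\qquad
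\Res\frac{dt}{\sigma^4}=\frac{4\Upsilon}{q^5},
\end{equation}
where
$$\Upsilon=3\Phi'^2-\Phi\Phi''=\tfrac12\Phi^4\,(\Phi^{-2})''.$$

\subsection{Rigidity}

If a power $\vartheta^n$ of a function $\vartheta$ is a polynomial, we write $\ord_o\vartheta$ and $\deg\vartheta$ for the order at $o$ and the degree of $\vartheta^n$, divided by $n$.

\begin{proposition} \label{prop/rigidity}
Let $G\in\cR$ be a non-trivial integral of $H_0$. Suppose that $dG\wedge d(q\vartheta)=0$ on $\Sigma$, where $\vartheta(W)$ is a root of a non-zero element of $\K$. Then $\Gamma$ is rational, a positive power of $\vartheta$ is a polynomial, and the following hold.
\begin{itemize}
\item[(1)] If $o$ is a simple pole of $\Gamma$, then $\ord_o\vartheta\ge\frac12$.
\item[(2)] If $o$ is a pole of order $j+1\ge2$ and $\ord_o\vartheta<j+\frac12$, then $j=1$, $\vartheta$ is a constant multiple of $W-o$, and $\Gamma$ has no other poles.
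\item[(3)] If $\phi_0\ne0$, then $\deg\vartheta\le1$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\kappa=q\vartheta$. By assumption, $G|_\Sigma=\Theta(\kappa)$ for a Laurent polynomial $\Theta$ with constant coefficients. Let $n$ and $P$ be as in Lemma~\ref{lemma/integrals}. If $n=0$, then $P$ is constant and $G$ is trivial. So $n\ge1$ and $\Gamma$ is rational. Multiplying $\vartheta$ by a constant, we may assume that $\Theta$ is monic and $\vartheta^n=P$.

Fix a large value of $\eta$. On the surface $W=\eta+y^2$ the function $G$ is a polynomial in $c$ with coefficients depending on $y$. These coefficients are constant, since $DG=Dc=0$. Restricting to $\Sigma$, we obtain
\begin{equation} \label{eq/identity}
P(\eta)\,c^n+(\text{lower powers of }c)=\Theta(\kappa).
\end{equation}
Here $c$ and $\kappa$ are functions of $W$, given by
$$y=\sqrt{W-\eta},\qquad \kappa=-\frac{\Phi\vartheta}{y},\qquad dc=\frac{\Phi\,dW}{2y^3}.$$
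The last formula follows by differentiating the definition of $c$ with $q=-\Phi/y$. Since $\Phi$ and $\vartheta$ are algebraic, \eqref{eq/identity} continues analytically in $W$. It shows that $\kappa$ cannot tend to infinity while $c$ stays bounded.

At a simple pole $o$ the function $c$ is bounded, and $\kappa$ has order $\ord_o\vartheta-\frac12$. This gives (1). At $W=\infty$ the function $c$ is bounded, and $\kappa$ grows like $W^{\deg\vartheta-1}$ if $\phi_0\ne0$. This gives (3).

In the situation of (2), both $c$ and $\kappa$ tend to infinity as $W\to o$. Hence $(\kappa/c)^n\to P(\eta)$. On the other hand,
$$c\sim\frac{(W-o)\,\Phi}{(1-2j)\,y^3},\qquad\text{so that}\qquad \frac{\kappa}{c}\sim(2j-1)(o-\eta)\frac{\vartheta}{W-o}.$$
It follows that $P(W)/(W-o)^n$ has a finite limit $C\ne0$ at $o$, and that
$$P(\eta)=C\,(2j-1)^n(o-\eta)^n$$
for all large $\eta$. Comparing this with the definition of $C$, we get $|2j-1|=1$. Thus $j=1$ and $\vartheta$ is a multiple of $W-o$. At any other pole $\vartheta$ would have order zero, which contradicts (1) or the part of (2) just proved.
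\end{proof}

\begin{remark}
For $\Phi=\mu_1(W-o_1)^{-1/2}+\mu_2(W-o_2)^{-1/2}$ one has
$$\Upsilon=-\tfrac34\,\mu_1\mu_2\,(o_1-o_2)^2\big((W-o_1)(W-o_2)\big)^{-5/2}.$$
The last residue in \eqref{eq/residues} is then a function of $q^2(W-o_1)(W-o_2)$. This is the form that Euler's separation constant takes on $\Sigma$.
\end{remark}

\section{Integrability of Newtonian fields} \label{sec/newton}

In this section $V$ is an integrable gravitational field, unless stated otherwise.

\subsection{The null limit}

Let $(e_1,e_2,u)$ be a positively oriented orthonormal frame and let $n=e_1+ie_2$, so that $n\cdot n=0$. Introduce the complex coordinates
$$U=\sigma^2=\bar n\cdot x,\qquad W=r^2/U,\qquad \psi=u\cdot x/U,$$
with conjugate momenta $p_U,q,L$. The Euclidean metric becomes $dU\,dW+U^2d\psi^2$, and
$$s=\sigma^{-1}W^{-1/2},\qquad \bar n\cdot X=\frac1W,\qquad u\cdot X=\frac{\psi}{W},\qquad n\cdot X=\frac1{\sigma^{2}}-\frac{\psi^2}{W}.$$
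We extend the weights of Section~\ref{sec/model} by giving $\psi$ and $L$ the weights $-1$ and $\frac32$. By Proposition~\ref{prop/infinity}, every polynomial integral is a series of homogeneous elements of $\cR[\psi,L]$ of decreasing weights. We call the first non-zero one its \textit{leading term}. Leading terms of commuting functions commute.

Since $|x-a|^2=U(W-n\cdot a)$ up to terms of lower weight, the leading term of $H$ is
\begin{equation} \label{eq/null}
H_n=2p_Uq+\frac{L^2}{2\sigma^4}-\frac{\Phi_n(W)}{\sigma},\qquad \Phi_n(W)=\int\frac{dm(a)}{\sqrt{W-n\cdot a}} .
\end{equation}
The function associated with $\Phi_n$ is
$$\Gamma_n(\eta)=\int\frac{dm(a)}{\eta-n\cdot a}=\sum_{l\ge0}\frac{Q_l(n)}{\eta^{l+1}},\qquad Q_l(n)=\int(n\cdot a)^l\,dm(a).$$
The restriction of $Q_l$ to the null cone determines the $l$-th multipole moment. So the functions $\Gamma_n$ determine $V$, and $\Gamma_n\ne0$ for generic $n$.

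\begin{lemma} \label{lemma/leading}
For an open dense set of frames, $H_n$ has a homogeneous integral in $\cR[L]$ that is not a polynomial in $H_n$ and $L$.
\end{lemma}

\begin{proof}
Suppose that a function has degree $d$ in $x$ and degree $e$ in $p$, and that it is multiplied by $e^{-ib\theta}$ under the rotation by an angle $\theta$ about $u$. Checking this on the coordinates, we see that its weight is $d-e/2+b$. The function $L$ generates a complex rotation that raises $b$ by one.

Decompose $F=I_1$ into components with given $d$, $e$ and spin $l$. Let $\nu$ be the largest value of $d-e/2+l$ among the non-zero components. It is finite by Proposition~\ref{prop/infinity}. In any frame, $F$ has no terms of weight above $\nu$. Its term $G$ of weight $\nu$ is a sum of vectors with $b=l$, so $\{L,G\}=0$. For an open dense set of frames $G\ne0$.

Suppose that $G=\alpha H_n^k$ in some frame, with $\alpha\ne0$. Then $k=-\nu$, and $\alpha T^k$ is the component of $F$ with $(d,e,l)=(0,2k,0)$. So $\alpha$ is real and does not depend on the frame. By analyticity, the equality $G=\alpha H_n^k$ holds either on a nowhere dense set of frames or for all frames. In the latter case we replace $F$ by $F-\alpha H^k$, which lowers $\nu$. This can happen only finitely many times, as $2k\le\deg F$. We may therefore assume that $G\notin\C[H_n]$ for an open dense set of frames.

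If $G\notin\C[H_n,L]$, we are done. Otherwise $G$ is a polynomial in $H_n$ and $L$ that depends on $L$. The leading term of any element of $\C[H,I_1,I_2]$ commutes with $H_n$ and $G$, and hence with $L$, so it belongs to $\cR[L]$. The elements of degree at most $m$ in this algebra form a space of dimension at least $\mathrm{const}\cdot m^3$, and their leading terms span a space of the same dimension. The corresponding part of $\C[H_n,L]$ has dimension $O(m^2)$. So some leading term lies outside $\C[H_n,L]$.
\end{proof}

\begin{proposition} \label{prop/degree}
For an open dense set of frames, $\Gamma_n$ is rational of degree at most two.
\end{proposition}

\begin{proof}
We have $H_n/2=H_0+L^2/(4\sigma^4)$, where $H_0$ is \eqref{eq/model} with $\Phi=-\Phi_n/2$. Write the integral of Lemma~\ref{lemma/leading} as $L^iG_i+L^{i+1}G_{i+1}+\cdots$. Subtracting a polynomial in $H_n$ and $L$, we may assume that $G_i\notin\C[H_0]$. Then $G_i$ is a non-trivial integral of $H_0$, and
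$$\{G_i,\tfrac14\sigma^{-4}\}+\{G_{i+2},H_0\}=0 .$$
By Lemma~\ref{lemma/residue} and \eqref{eq/residues}, $dG_i\wedge d(\Upsilon/q^5)=0$ on $\Sigma$. If $\Upsilon=0$, then $\Phi^{-2}$ is linear and $\Gamma_n$ has degree one. Otherwise Proposition~\ref{prop/rigidity} applies with $\vartheta=\Upsilon^{-1/5}$. We use the identity
\begin{equation} \label{eq/monomial}
\Upsilon=j(2j+1)\,W^{-2j-3}\qquad\text{for}\qquad\Phi=W^{-j-1/2}.
\end{equation}

{\bf Case 1}, $\Gamma_n$ has a pole $o$ of order $j+1\ge2$. By \eqref{eq/monomial}, $\ord_o\vartheta=(2j+3)/5<j+\frac12$. By part (2) of Proposition~\ref{prop/rigidity}, $\Gamma_n$ has degree two.

{\bf Case 2}, $\Gamma_n$ has $N$ poles, all simple. By part (1), $\deg\vartheta\ge N/2$. If $M\ne0$, part (3) gives $N\le2$. If $M=0$, let $Q_l(n)$ be the first non-zero coefficient. Then $1\le l\le N-1$, and \eqref{eq/monomial} gives $\deg\vartheta=(2l+3)/5$. Hence $N/2\le(2N+1)/5$, and again $N\le2$.
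\end{proof}

\subsection{Scattering at high energies}

It remains to understand how the poles depend on $n$. For this we integrate along real straight lines.

\begin{lemma} \label{lemma/constant}
On an open set of null vectors for which $\Gamma_n$ has two simple poles, the residues of $\Gamma_n$ are locally constant.
\end{lemma}

\begin{proof}
Subtracting a polynomial in $H$ from $I_1$, we get an integral whose part $S$ of top degree $k$ in $p$ is not a function of $|p|$. Then $S$ is a Euclidean Killing tensor, and the part $S_2$ of degree $k-2$ satisfies $p\cdot\partial_xS_2=\nabla V\cdot\partial_pS$.

Consider a line $x=b+tu$, $p=u$, where $b\perp u$ is large, and put $\eta=n\cdot b$. Let $S_x$ and $S_p$ be the gradients of $S$ at $(b,u)$. They are polynomials in $\eta$ and $\bar\eta$, and $u\cdot S_x=0$. Since $S$ is invariant under the free flow, along the line we have
\begin{equation} \label{eq/line}
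\frac{dS_2}{dt}=\nabla V(b+tu)\cdot(S_p-tS_x).
\end{equation}
We integrate this over $|t|\le t_0$ and let $t_0\to\infty$. By Proposition~\ref{prop/infinity}, the left-hand side gives a Laurent series in $1/t_0$ whose coefficients are polynomials in $b$. So its limit is a polynomial in $\eta$ and $\bar\eta$.

The right-hand side of \eqref{eq/line} is the variation of $V(b+tu)$ for $\delta b=S_p$, $\delta u=-S_x$. Correspondingly, $\delta n=(n\cdot S_x)u$. By \eqref{eq/mass},
$$\int_{-t_0}^{t_0}V(b+tu)\,dt=-2M\log(2t_0)+2\,\mathrm{Re}\int\log\big(n\cdot(b-a)\big)\,dm(a)+o(1),$$
and this formula can be differentiated in $b$ and $u$. The limit is therefore $2\,\mathrm{Re}\,A$, where
$$A=(n\cdot S_p)\,\Gamma_n(\eta)-(n\cdot S_x)\,\Lambda_n(\eta),\qquad \Lambda_n(\eta)=\int\frac{u\cdot a}{\eta-n\cdot a}\,dm(a).$$
Negative powers of $\eta$ do not occur in $\bar A$. Hence $A$ is itself a polynomial in $\eta$ and $\bar\eta$.

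The tangent plane of the null cone at $n$ is spanned by $n$ and $u$, and the residues of $\Gamma_n$ do not change when $n$ is rescaled. Suppose that they are not locally constant. Then $\Lambda_n'=-(u\cdot\partial_n)\Gamma_n$ has a non-zero residue for an open set of frames, so $\Lambda_n$ is not rational. Since $\Gamma_n$ is rational, comparing powers of $\bar\eta$ in $A$ gives $n\cdot S_x=0$. As $S_x$ is real and orthogonal to $u$, it vanishes, and $S$ does not depend on $x$. Then $A=(n\cdot S_p)\Gamma_n$ tends to zero as $\eta\to\infty$, so $n\cdot S_p=0$. This means that $S$ is a function of $|p|$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem/newton}}

\textit{Sufficiency.} The fields (E) have the integrals written in \cite[Section~2]{MDEW}. The same formulas give real integrals for complex conjugate centers. For (D), the integrals are the angular momentum about an axis parallel to $d$ and $\frac12|\ell|^2-d\cdot x/r$. The fields (M) are of St\"ackel form; see Appendix~\ref{appendix/triaxial}.

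\textit{Necessity.} By Proposition~\ref{prop/degree}, $\Gamma_n$ has degree at most two for generic $n$. It has degree two exactly when $Q_0Q_2-Q_1^2\ne0$. If this expression vanishes on the whole null cone, then $\Gamma_n=M/(\eta-Q_1(n)/M)$ and $V$ is a Kepler field.

Otherwise the denominator of $\Gamma_n$ is $\eta^2-\alpha(n)\eta-\beta(n)$, where $\alpha$ and $\beta$ are found from $Q_{l+2}=\alpha Q_{l+1}+\beta Q_l$, $l=0,1$. They are rational functions with real coefficients, homogeneous of degrees one and two. The poles of $\Gamma_n$ are bounded by a constant times $|n|$. So $\alpha$ and $\beta$ have no poles on the null cone, and they are the restrictions of a real linear and a real quadratic form. Translating the origin so that $\alpha=0$, we get
$$\Gamma_n(\eta)=\frac{M\eta+d\cdot n}{\eta^2-B(n)},$$
where $d\in\R^3$ and $B$ is a real quadratic form.

{\bf Case 1}, $B$ vanishes on the null cone. Then $V$ is of type (D).

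{\bf Case 2}, $B$ does not vanish on the cone and $d\ne0$. The residues are $\frac12\big(M\pm d\cdot n/\sqrt{B}\big)$. By Lemma~\ref{lemma/constant}, $B=\lambda(d\cdot n)^2$ on the cone, for a real $\lambda\ne0$. Thus $V$ is of type (E), with centers $\pm\sqrt\lambda\,d$ and strengths $\frac12(M\pm1/\sqrt\lambda)$.

{\bf Case 3}, $d=0$. In principal axes, $B=\sum a_in_i^2$. By Appendix~\ref{appendix/triaxial}, the field (M) has the same functions $\Gamma_n$, so it equals $V$. \qed

\section{Integrability of stationary vacuum fields} \label{sec/kerr}

Let \eqref{eq/metric} be asymptotically flat of mass $M\ne0$, and put $\xi=(1-\cE)/(1+\cE)$. The following is a form of the well-known analyticity at infinity \cite{BS, FHP}. For completeness it is proved in Appendix~\ref{appendix/kelvin}.

\begin{lemma} \label{lemma/kelvin}
We have $\xi=sZ(X)$, where $Z$ is analytic near $X=0$, $Z(0)=M$ and
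\begin{equation} \label{eq/kelvin}
(|X|^2Z\bar Z-1)\,\nabla^2Z=2\bar Z\,\big(Z^2+2Z\,X\cdot\nabla Z+|X|^2\,\nabla Z\cdot\nabla Z\big).
\end{equation}
Moreover, $\gamma\in\rho^2s^4\cA$ and $\omega\in\rho^2s^3\cA$.
\end{lemma}

\subsection{The null limit}

We set $p_t=-1$ and write $L=p_\varphi=L_z$. The geodesic flow then has the integral
\begin{equation} \label{eq/geodesic}
\cH=\tfrac14\big(1+g^{ab}p_ap_b\big)=\tfrac14\Big(1-\frac1f\Big)+fe^{-2\gamma}p_Up_W-\frac{f\,(L-\omega)^2}{(U-W)^2},
\end{equation}
which we take as the Hamiltonian. By Lemma~\ref{lemma/kelvin}, $2\cH$ is of the form \eqref{eq/class}.

Put $U=\sigma^2$. Then $s=\sigma^{-1}W^{-1/2}$ and $X_3=\frac12(\sigma^{-2}+W^{-1})$, and we can expand in $1/\sigma$ with coefficients in $\K$. Since $Z$ is an analytic function of $X_3$ and $|X|^2=s^2$,
$$\xi=\frac{\Phi(W)+i\Psi(W)}{\sigma}+O(\sigma^{-3}).$$
Here $\Phi$ and $\Psi$ are series of the type \eqref{eq/model} with real coefficients, $\Phi\sim MW^{-1/2}$ and $\Psi=O(W^{-3/2})$. Let $\Xi=\Phi^2+\Psi^2$. From $1/f=(1+\xi)(1+\bar\xi)/(1-\xi\bar\xi)$ and \eqref{eq/quadratures} we obtain
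\begin{equation} \label{eq/expansions}
\begin{gathered}
\frac1f=1+\frac{2\Phi}{\sigma}+\frac{2\Xi}{\sigma^2}+O(\sigma^{-3}),\qquad \omega=\sigma\Psi+O(1),\\
\gamma=\gamma_0(W)+O(\sigma^{-2}),\qquad \gamma_0'=-\Phi'^2-\Psi'^2 .
\end{gathered}
\end{equation}
The function $\gamma_0=O(W^{-2})$ is a series in $1/W$. We absorb it by passing to the coordinate $\widetilde W=W+O(1/W)$ with $d\widetilde W=e^{2\gamma_0}dW$. Its conjugate momentum is $q=e^{-2\gamma_0}p_W$. This change preserves $\K$ and the stated properties of $\Phi$ and $\Psi$.

\begin{lemma} \label{lemma/unique}
The series $\Phi+i\Psi$, as a function of $\widetilde W$, determines the metric.
\end{lemma}

\begin{proof}
By \eqref{eq/expansions},
$$\frac{d^2W}{d\widetilde W^2}=2\Big(\frac{d\Phi}{d\widetilde W}\Big)^2+2\Big(\frac{d\Psi}{d\widetilde W}\Big)^2.$$
Together with $W-\widetilde W\to0$, this determines $W$. So we know $\Phi+i\Psi$ as a function of $W$, that is, the restriction of $Z$ to the complex cone $X\cdot X=0$. By \eqref{eq/kelvin}, the Taylor term of $Z$ of degree $l$ is determined by the lower ones up to a multiple of the zonal harmonic of degree $l$. This harmonic does not vanish identically on the cone. Hence $Z$ is determined, and so are $f$, $\gamma$ and $\omega$.
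\end{proof}

From now on we use the new coordinate and drop the tilde. We give $L$, which is now a parameter, the weight $1$. Substituting \eqref{eq/expansions} into \eqref{eq/geodesic}, we get $\cH=H_0+H_1+\cdots$, where the terms have the weights $-1,-2,\dots$, and
\begin{align*}
H_0&=p_Uq-\frac{\Phi}{2\sigma},\\
H_1&=-\frac{\Xi}{2\sigma^2}-\frac{2\Phi\,p_Uq}{\sigma}-\frac{(L-\sigma\Psi)^2}{\sigma^4}
=-\frac{2\Phi H_0}{\sigma}-\frac{3\,\Xi}{2\sigma^2}+\frac{2L\Psi}{\sigma^3}-\frac{L^2}{\sigma^4}.
\end{align*}
Thus $H_0$ is the Hamiltonian \eqref{eq/model}, with $-\Phi/2$ in place of $\Phi$. By \eqref{eq/residues}, the residue of $H_1$ is
\begin{equation} \label{eq/K}
K=-\frac{3\,\Xi}{q}+\frac{4L\,(\Phi\Psi'-\Phi'\Psi)}{q^3}-\frac{L^2\,(3\Phi'^2-\Phi\Phi'')}{q^5}.
\end{equation}

\subsection{Integrable metrics}

\begin{proposition} \label{prop/kerr}
If the metric is integrable, then $\Phi+i\Psi=M(W-o)^{-1/2}$ for some $o\in\C$.
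\end{proposition}

\begin{proof}
At $p_t=-1$ the Killing tensor becomes a polynomial integral $F$ of $\cH$ that does not depend on $\varphi$. By homogeneity in the four-momentum, $F$ is not a polynomial in $\cH$ and $L$. By Proposition~\ref{prop/infinity}, it is a series of homogeneous elements of $\cR[L]$ of decreasing weights.

If the leading term $G$ of $F$ is a polynomial in $H_0$ and $L$, we subtract from $F$ the same polynomial in $\cH$ and $L$. This lowers the weight and does not raise the degree in the momenta. Only finitely many weights occur among the polynomials in $H_0$ and $L$ of bounded degree. So after finitely many steps $G\notin\C[H_0,L]$.

Let $G_1$ be the term of $F$ whose weight is one less than that of $G$. Then $G$ and $G_1$ satisfy the assumptions of Lemma~\ref{lemma/residue}, and
\begin{equation} \label{eq/dependent}
dG\wedge dK=0\ \text{ on }\Sigma,\text{ for every value of }L.
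\end{equation}
The coefficients of $G$ as a polynomial in $L$ are integrals of $H_0$, and not all of them are trivial. By \eqref{eq/K} and \eqref{eq/dependent}, the lowest non-trivial one satisfies the assumptions of Proposition~\ref{prop/rigidity} with $\vartheta=1/\Xi$. So $\Gamma$ is rational and a power of $1/\Xi$ is a polynomial. Since $\Xi\sim M^2/W$, we have $\deg\vartheta=1$. Parts (1) and (2) of the proposition leave three cases. In each of them we use that $\Psi^2=\Xi-\Phi^2=O(W^{-3})$.

{\bf Case 1}, one double pole $o$. Then $\Xi=M^2/(W-o)$ and
$$\Phi=M(W-o)^{-1/2}+d\,(W-o)^{-3/2},\qquad d\ne0 .$$
This gives $\Psi^2\sim-2Md/W^2$, which is impossible.

{\bf Case 2}, two simple poles $o_1\ne o_2$. Put $R_i=\sqrt{W-o_i}$. Then
$$\Xi=\frac{M^2}{R_1R_2},\qquad \Phi=\frac{\mu_1}{R_1}+\frac{\mu_2}{R_2},\qquad \mu_1+\mu_2=M .$$
The coefficient of $W^{-2}$ in $\Xi-\Phi^2$ is $\frac12M(\mu_2-\mu_1)(o_1-o_2)$. Hence $\mu_1=\mu_2=M/2$ and
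$$\Psi^2=-\frac{M^2}{4}\Big(\frac1{R_1}-\frac1{R_2}\Big)^2 .$$
So $\Phi+i\Psi$ equals $M/R_1$ or $M/R_2$.

{\bf Case 3}, one simple pole $o$. Then $\Phi=M(W-o)^{-1/2}$, and we have to show that $\Psi=0$. Fix a value $L\ne0$ for which $G$ is non-trivial. The last term of \eqref{eq/K} vanishes. In the coordinates $W$ and $\kappa=q/\Xi$ on $\Sigma$ we have
$$K=-3\big(\kappa^{-1}+\beta(W)\,\kappa^{-3}\big),\qquad \beta=-\frac{4L}{3}\cdot\frac{\Phi\Psi'-\Phi'\Psi}{\Xi^3}.$$
The restriction $G|_\Sigma$ is a Laurent polynomial in $\kappa$ of top degree at least one. Indeed, if $n=0$ in Lemma~\ref{lemma/integrals}, then the coefficient of $\kappa^{-2}$ in \eqref{eq/dependent} gives $P'=0$, and $G$ is trivial.

We claim that $\beta$ is constant. Suppose that $\beta'\ne0$. Let $B$ be a Laurent polynomial in $\kappa$ of top degree $n\ge1$ with $dB\wedge dK=0$. Then $dB=\widehat B\,dK$, where
$$\widehat B=\frac{\partial_\kappa B}{\partial_\kappa K}=-\frac{\kappa^3\,\partial_WB}{3\beta'}.$$
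The second expression shows that $\widehat B$ is a Laurent polynomial whose lowest exponent exceeds that of $B$ by at least three. The first shows that its top degree is exactly $n+1$. Also $d\widehat B\wedge dK=0$. Starting from $G$ and iterating, we reach a non-zero Laurent polynomial whose lowest exponent exceeds its top degree. This proves the claim.

Put $v=\Psi/\Phi$, so that $v\to0$ at infinity and $\Xi=\Phi^2(1+v^2)$. The claim means that
$$\frac{v'}{(1+v^2)^3}=\frac{C}{(W-o)^2}$$
for a constant $C$. If $C\ne0$, then $v$ is not constant and
$$\int_0^v\frac{dv_1}{(1+v_1^2)^3}=-\frac{C}{W-o}.$$
The left-hand side is $\frac38\arctan v$ plus a rational function of $v$. But $\Xi$ is algebraic, so $v$ is an algebraic function of $W$, and the right-hand side is algebraic in $v$. This is a contradiction. Hence $C=0$ and $\Psi=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem/kerr}}

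\textit{Sufficiency.} The Kerr metric is integrable by Carter's constant \cite{Carter}.

\textit{Necessity.} Consider the Kerr metric with mass $M$ and parameter $a$, centered at $z=z_0$. For a suitable sign convention for $a$, it has
$$Z=M\big(1+(z_0+ia)X_3+O(|X|^2)\big).$$
Proposition~\ref{prop/kerr} applies to this metric, and comparing the coefficients of $W^{-3/2}$ gives $o=z_0+ia$. So every series $M(W-o)^{-1/2}$ comes from a Kerr metric. By Proposition~\ref{prop/kerr} and Lemma~\ref{lemma/unique}, an integrable metric coincides with one of these. \qed

\section{Discussion} \label{sec/discussion}

We have shown that polynomial integrals of higher degree give no new integrable gravitational fields, either in Newton's theory or among the stationary axisymmetric vacuum metrics of non-zero mass. For an axisymmetric Newtonian body the answer takes a simple form: a third polynomial integral exists if and only if the potential on the axis, near infinity, is a rational function of degree at most two. In particular, no finite sum of zonal harmonics that goes beyond the dipole has one. In relativity, integrability of the geodesic flow far from the source already forces all multipole moments to take their Kerr values.

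Theorem~\ref{theorem/newton} also gives the range of the theory of \cite{MDEW} among gravitational fields with polynomial integrals. Scattering monodromy was computed there for real centers. The only other cases are complex conjugate centers, merged centers and the triaxial family.

Our results do not cover integrals that are rational in the momenta, stationary metrics without axial symmetry, or Newtonian fields with only one additional integral. We conjecture that a gravitational field with a polynomial integral independent of the energy is axisymmetric or belongs to the family (M).

\appendix

\section{Proof of Lemma~\ref{lemma/kelvin}} \label{appendix/kelvin}

In terms of $\xi$, the Ernst equation is $(\xi\bar\xi-1)\nabla^2\xi=2\bar\xi\,\nabla\xi\cdot\nabla\xi$. For $\xi=|X|Z(X)$ we have $\nabla_x^2\xi=|X|^5\nabla_X^2Z$ and $\nabla_x\xi\cdot\nabla_x\xi=|X|^4\,\nabla_X\xi\cdot\nabla_X\xi$. This gives \eqref{eq/kelvin} for $X\ne0$. By asymptotic flatness, $Z\to M$ and $|X|\,\nabla Z$ is bounded as $X\to0$. So $\nabla^2Z$ is bounded, the singularity is removable, and $Z$ is a $C^1$ solution with H\"older derivatives. By elliptic regularity $Z$ is smooth. Smooth solutions of analytic elliptic systems are analytic \cite{Morrey}.

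Put $\alpha=1/U$ and $\beta=1/W$. Then
$$s^2=\alpha\beta,\qquad X_3=\frac{\alpha+\beta}2,\qquad U-W=\frac{\beta-\alpha}{s^2},\qquad (\alpha-\beta)^2=-4\rho^2s^4 .$$
A convergent series in $\alpha,\beta,s$ that is symmetric in $\alpha$ and $\beta$ belongs to $\cA$. An antisymmetric one belongs to $(\alpha-\beta)\cA$. By \eqref{eq/quadratures},
$$r\partial_r\gamma=\frac{(U-W)(U\cE_U\bar\cE_U-W\cE_W\bar\cE_W)}{4f^2},\qquad r\partial_r\omega=\frac{(U-W)(U\chi_U-W\chi_W)}{2f^2}.$$
The series $\cE-1$, $\bar\cE-1$ and $\chi$ are divisible by $s$, and the operators $\alpha\partial_\alpha$, $\beta\partial_\beta$ preserve this property. Since $U\cE_U\bar\cE_U=\alpha\,(\alpha\partial_\alpha\cE)(\alpha\partial_\alpha\bar\cE)$, the second factor in the first numerator lies in $s^2(\alpha-\beta)\cA$. Similarly, the second factor in the second numerator lies in $s(\alpha-\beta)\cA$. Hence $r\partial_r\gamma\in\rho^2s^4\cA$ and $r\partial_r\omega\in\rho^2s^3\cA$. All terms of these series are homogeneous of negative degree. Integrating them along rays from infinity, where $\gamma$ and $\omega$ vanish, we get the result. \qed

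\section{The triaxial field} \label{appendix/triaxial}

Put
$$\Pi(\lambda)=\prod_i(\lambda+a_i),\qquad w(x,\lambda)=1-\sum_i\frac{x_i^2}{\lambda+a_i}=\frac{\prod_j(\lambda-\lambda_j)}{\Pi(\lambda)} .$$
The field (M) can be written as
\begin{equation} \label{eq/triaxial}
V=-M\Res_{\lambda=\lambda_1}\frac{d\lambda}{w\sqrt\Pi}=-\frac{M}{\sqrt{\Pi(\lambda_1)}\,\sum_ix_i^2/(\lambda_1+a_i)^2}.
\end{equation}
It is harmonic for large $r$, because $\nabla_x^2\big(w^{-1}\Pi^{-1/2}\big)=-4\,\partial_\lambda\big(w^{-2}\Pi^{-1/2}\big)$ has no residue. For distinct $a_i$ it is a St\"ackel potential in ellipsoidal coordinates, so it has three commuting quadratic integrals. Their coefficients are analytic for large $r$, since they are symmetric in $\lambda_2$ and $\lambda_3$.

We now compute $\Phi_n$. Let $B=\sum a_in_i^2$. To leading weight, $x=Un/2$ and $\lambda_1=U\Lambda$, where
$$\Lambda^2-W\Lambda+\frac B4=0,\qquad \sqrt\Lambda=\tfrac12\Big(\sqrt{W+\sqrt B}+\sqrt{W-\sqrt B}\Big).$$
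To the same order,
$$\sum_i\frac{x_i^2}{(\lambda_1+a_i)^2}=\frac{W\Lambda-B/2}{U\Lambda^3}=\frac{\sqrt{W^2-B}}{U\Lambda^2}.$$
Substituting this into \eqref{eq/triaxial}, we obtain
$$\Phi_n=\frac{M\sqrt\Lambda}{\sqrt{W^2-B}}=\frac M2\sum_\pm\big(W\pm\sqrt B\big)^{-1/2},\qquad \Gamma_n(\eta)=\frac{M\eta}{\eta^2-B(n)} .$$
If two of the $a_i$ coincide, then $B$ is a real multiple of a square on the null cone. In this case $V$ is of type (E), with equal strengths.

\end{document}
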